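\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\Kb}{\overline K}
\newcommand{\hh}{\widehat h}
\newcommand{\hs}{\mathsf h}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\geo}{\mathrm{geo}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\title[An open image theorem for arboreal representations]{An open image theorem for arboreal Galois representations over global function fields}
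\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a rational function of degree $d\geq2$ over a global function field of characteristic $p>d$, and let $\beta$ be a point that is not post-critical. We prove that the arboreal Galois representation attached to $(\phi,\beta)$ has open image if and only if the generic geometric representation of $\phi$ is surjective and the diagonal is the only periodic curve of $\phi\times\phi$ through $(\beta,\beta)$. We assume no Diophantine conjecture and no irreducibility of the iterates. As an application, we prove R.\ Jones' finite index conjecture for quadratic rational functions over every global field of odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a global function field of characteristic $p$ and let $\phi\in F(x)$ have degree $d$. Throughout the paper $2\leq d<p$, and $\phi^n$ is the $n$-th iterate. A point of $\PP^1$ is \emph{wandering} if its forward orbit is infinite, and \emph{post-critical} if it equals $\phi^n(\gamma)$ for a critical point $\gamma$ and some $n\geq1$. If $\beta\in\PP^1(F)$ is not post-critical, the sets $\phi^{-n}(\beta)$ are the levels of a regular rooted $d$-ary tree $\T(\beta)$. The action of $\Gal(F^\sep/F)$ on this tree is the \emph{arboreal Galois representation} of $(\phi,\beta)$, and we write $G_\infty(\phi,\beta)\subseteq\Aut(\T(\beta))$ for its image.

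The basic problem of the subject, modelled on Serre's open image theorem, is to decide when this image has finite index \cite[Question 1.1]{jones}. Our answer uses the following notions. Put $k=\overline{\mathbb F}_p$ and $K=Fk$.

\begin{definition}\leavevmode
\begin{enumerate}
\item The \emph{geometric part} $G_\infty^\geo(\phi,\beta)$ is the image of $\Gal(F^\sep/K)$.
\item Let $Z$ be an indeterminate. We call $\phi$ \emph{full} if the Galois group of $\T(Z)$ over $\Kb(Z)$ is $\Aut(\T(Z))$.
\item We call $\beta$ \emph{special} if $(\beta,\beta)$ lies on an irreducible curve in $\PP^1\times\PP^1$ over $\Kb$, other than the diagonal, that is periodic under $\phi\times\phi$.
\end{enumerate}
\end{definition}

For example, periodic points are special, and so are the fixed points of a non-trivial M\"obius transformation commuting with $\phi$. Periodic subvarieties were proposed as obstructions to finite index by Bridy, Doyle, Ghioca, Hsia and Tucker \cite{question}.

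The known general finite index theorems concern polynomials. Over number fields they rely on the $abc$ or Vojta conjectures, together with hypotheses on the factorization of the iterates \cite{bt,gnt,jkl}. Over function fields of characteristic zero there are unconditional theorems for quadratic, cubic and unicritical polynomials \cite{unicritical,bt,hindes}. In odd characteristic, Ferraguti and Micheli \cite{fm} bounded the squarefree Zsigmondy set of a non-isotrivial, non-square, monic quadratic polynomial over $k[t]$. This gives finite index when all iterates are irreducible, and it led them to prove surjectivity for $x^2+t$. Hindes and Jones \cite{hj} treated further polynomials by means of Riccati equations.

These arguments look for a prime at which one critical orbit meets $\beta$ for the first time, with suitable multiplicity. When there are several wandering critical points, one must also prevent different orbits from sharing their primes. This is a dynamical gcd problem, of the kind studied by Huang \cite{huang} under Vojta's conjecture. Our first result says that almost all prime divisors are simple, primitive and not shared. We write $\hh$ for the canonical height relative to $K$.

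\begin{theorem}\label{primitive}
Let $\phi$ be full and let $\beta$ be neither post-critical nor special. Assume that the critical points are $K$-rational and that $(\phi,\beta)$ is not conjugate over $K$ to a pair defined over $K^p$. Fix a wandering post-critical point $c$ and an integer $L\geq0$. Then there are
\[(1+o(1))\,d^n\,\hh(c)\]
places of $K$ at which $\phi^n(c)$ meets $\beta$ with multiplicity one and no other critical value of $\phi^{n+L}$ meets $\beta$.
\end{theorem}

The key point is that the Hasse derivatives of two unrelated critical orbits are algebraically independent. This lets us bound their common divisors with jet differentials.

The second difficulty is that the iterates may factor. We show that all but finitely many vertices of $\T(\beta)$ have the largest possible Galois group up to any fixed depth (Theorem \ref{local}). For full maps this contains the eventual stability conjectured by Jones and Levy \cite{jl}. Together, the two results give our main theorem.

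\begin{theorem}\label{main}
Let $F$ be a global function field of characteristic $p$, let $\phi\in F(x)$ have degree $2\leq d<p$, and suppose that $\beta\in\PP^1(F)$ is not post-critical. The following are equivalent:
\begin{enumerate}
\item $G_\infty(\phi,\beta)$ has finite index in $\Aut(\T(\beta))$;
\item $G_\infty^\geo(\phi,\beta)$ has finite index in $\Aut(\T(\beta))$;
\item $\phi$ is full and $\beta$ is not special.
\end{enumerate}
\end{theorem}

In degree two, Jones conjectured a complete list of exceptions \cite[Conjecture 3.11]{jones}. We deduce his conjecture for all global fields of odd characteristic.

\begin{theorem}\label{quadratic}
Let $F$ be a global function field of odd characteristic. Let $\phi\in F(x)$ have degree $2$ and critical points $\gamma_1,\gamma_2$, and suppose that $\beta\in\PP^1(F)$ is not post-critical. Then $G_\infty(\phi,\beta)$ has infinite index if and only if one of the following holds:
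\begin{enumerate}
\item $\phi$ is post-critically finite;
\item $\phi^{r+1}(\gamma_1)=\phi^{r+1}(\gamma_2)$ for some $r\geq1$;
\item $\beta$ is periodic;
\item a non-trivial M\"obius transformation commutes with $\phi$ and fixes $\beta$.
\end{enumerate}
\end{theorem}

The proofs use derivations, so they do not apply to number fields. Unlike those of \cite{fm}, they give no explicit bound on the index.

The paper is organized as follows. Section \ref{sec:jets} proves the independence of derivatives, and Section \ref{sec:divisors} deduces Theorem \ref{primitive}. Section \ref{sec:local} studies the Galois groups of deep vertices. Theorems \ref{main} and \ref{quadratic} are proved in Sections \ref{sec:main} and \ref{sec:quadratic}.

\subsection*{Notation and conventions}
The letter $v$ usually denotes a valuation of $\Kb$ extending the normalized valuation at a place of $K$, and $v^+=\max\{v,0\}$. If $M/K$ is finite, the measure $dv$ gives mass $e/[M:K]$ to the valuations above a place of $M$ with ramification index $e$. Thus $\int v(u)\,dv=0$ and $h(u)=\int v^+(u)\,dv$ for $u\neq0$. We have $\hh=h+O(1)$ and $\hh\circ\phi=d\,\hh$. By Northcott's theorem, $\hh$ is positive exactly at the wandering points. The vertices of $\T(\beta)$ have bounded height.

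Two points \emph{meet} at $v$ if they have the same reduction. Distinct points $a,b\in\PP^1(K)$ meet at no more than $h(a)+h(b)$ places. Two points lie in the same \emph{grand orbit} if their forward orbits intersect.

We write $\T_L(w)$ for $\T(w)$ truncated at level $L$, and $G_L(w)$ for its Galois group over $K(w)$. The subgroup of $\Aut(\T)$ fixing level $L$ pointwise is $\St(L)$. For $w\in K^\sep$, with $K(w)$ of genus $g_w$, we put
\[N(w)=[K(w):K],\qquad H(w)=3+\frac{2g_w-2}{N(w)}\geq1.\]

\section{Jets of orbits}\label{sec:jets}

Until the end of Section \ref{sec:local}, we assume that $\phi$ is full and that $\beta$ is neither post-critical nor periodic. Since $\Aut(\T)$ has infinitely many open subgroups of index $2$, Kummer theory shows that the post-critical set is infinite. We fix a wandering critical point $\gamma$ and put $c_l=\phi^l(\gamma)$.

\subsection{Normalizations}
Critical points are roots of the derivative of multiplicity less than $p$, so they are separable over any field of definition of $\phi$. We extend $F$ to make them rational. If a $\mathrm{PGL}_2(K)$-conjugate of $\phi$ is defined over $K^{p^e}$, then so are the cross-ratios of the $c_l$, and these are not all constant. Hence there is a largest such $e$. We put $K_1=K^{p^e}$ and conjugate so that $\phi\in K_1(x)$. Purely inseparable extensions do not change Galois groups, so we may replace $K$ by $K_1(\beta)$. Thus
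\begin{equation}\label{dichotomy}
\text{either }K=K_1,\quad\text{or}\quad\phi\in K^p(x)\text{ and }\beta\notin K^p.
\end{equation}
Under the hypotheses of Theorem \ref{primitive}, these steps leave $K$ unchanged.

The canonical heights on a grand orbit lie in a geometric progression, whereas $\hh(u^n)=nh(u)+O(1)$. After conjugating over $K_1$, we may therefore assume that $\infty$ is outside the grand orbits of $\beta$ and of the critical points.

Fix a homogeneous lift of $\phi$. Let $S$ be a non-empty finite set of places of $K$, outside which the lift has good reduction and $\beta$ meets no preperiodic post-critical point. Let $E$ be the product of the local degrees of $\phi$ at its wandering critical points. Then $p\nmid E$, and the local degree of any iterate at a wandering point divides $E$.

Choose $t\in K\setminus K^p$ and write $u'=du/dt$. For $u\in K^\sep$, the differential $dt$ has at most $(H(u)+2h(t))N(u)$ zeros on $K(u)$. Consequently
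\begin{equation}\label{derivative}
h(u')\leq 2h(u)+H(u)+O(1).
\end{equation}
If $u$ is a vertex of $\T(\beta)$, then $K(u)/K(\phi(u))$ is tame. It ramifies only above $S$ and where $\phi(u)$ meets a critical value of $\phi$. The Hurwitz formula gives
\begin{equation}\label{genus}
0\leq H(u)-H(\phi(u))=O(1),\qquad H(u)=O(1+\log N(u)).
\end{equation}

Let $u^{[m]}$ denote the Hasse derivatives on $K_1^\sep$ with respect to a separating element $t_1$ of $K_1$, where $t_1=t$ if $K=K_1$. For $u\in K_1$ we have $h(u^{[m]})\leq(m+1)h(u)+O_m(1)$. Consider
\[R=\Kb(X_0)[X_1,X_2,\dots],\]
where $X_m$ has weight $m$, and write $P[u]=P(u,u^{[1]},u^{[2]},\dots)$. The chain rule gives a $\Kb$-algebra endomorphism $\phi^*$ of $R$ with $(\phi^*P)[u]=P[\phi(u)]$. It does not increase weights, and
\begin{equation}\label{chain}
\phi^*X_0=\phi(X_0),\qquad\phi^*X_m=\phi_x(X_0)X_m+\Theta_m(X_0,\dots,X_{m-1})\quad(m\geq1).
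\end{equation}
Here $\phi_x$ is the usual derivative, and the denominators vanish only at poles of $\phi$. The same holds for the iterates.

The set $A_i=\phi^{-i}(\gamma)$ lies in $K_1^\sep$ and has at least $d^i/E$ elements. We will use the following consequence of \eqref{chain}.

\begin{remark}\label{restriction}
Let $P$ be a polynomial in $X_0,\dots,X_i$ with $i\geq1$. Let $1\leq l\leq j$ and $a\in A_{j-l}$. The restriction of $\phi^{j*}P$ to $X_0=a$ does not involve $X_i$, because $a$ is critical for $\phi^j$. It is non-zero if $P[c_l]\neq0$, as one sees by substituting $X_m=a^{[m]}$.
\end{remark}

\subsection{A height inequality}
Fix a non-principal ultrafilter on $\mathbb N$ and a sequence of real numbers $\lambda_n\geq1$, called the \emph{scale}. The sequences $(u_n)$ in $\Kb$ with $h(u_n)=O(\lambda_n)$, taken modulo the ultrafilter, form a field $\mathcal F\supseteq\Kb$. On it we put $\hs(u)=\lim h(u_n)/\lambda_n$. A subfield is \emph{negligible} if $\hs$ vanishes on it. The next lemma is a version of the generic height inequalities of Habegger \cite{habegger} and Silverman \cite{silverman}.

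\begin{lemma}\label{height}
Let $\cK$ be negligible, and let $u_1,\dots,u_m\in\mathcal F$ be algebraically independent over $\cK$. Let $M\subseteq\mathcal F$ be a finite extension of $\cK(u_1,\dots,u_m)$ and let $u_0\in M$. Put $e_i=[M:\cK(u_j:j\neq i)]$ if this is finite, and $e_i=0$ otherwise. Then
\[e_0\,\hs(u_0)\leq m\sum_{i=1}^me_i\,\hs(u_i).\]
\end{lemma}

\begin{proof}
We may assume $u_0\neq0$ and $M=\cK(u_0,\dots,u_m)$. The $e_i$ are then the partial degrees of the irreducible relation $\Phi(U_0,\dots,U_m)$ among the $u_i$. For large $n$ put $\delta_i=\lfloor mne_i/e_0\rfloor+1$. Modulo $\Phi$, the polynomials of degree $<n+e_0$ in $U_0$ and $<\delta_i$ in $U_i$ span a space of dimension at most
\[(n+e_0)\prod\delta_i-n\prod(\delta_i-e_i)\leq\Big(e_0+n\sum\frac{e_i}{\delta_i}\Big)\prod\delta_i<2e_0\prod\delta_i.\]
Hence $A(u)=u_0^nB(u)$ for polynomials $A,B$, not both zero, of degree $<e_0$ in $U_0$ and $<\delta_i$ in $U_i$. A non-zero polynomial of this shape does not vanish at $u$. So $u_0^n=A(u)/B(u)$, and $n\hs(u_0)\leq e_0\hs(u_0)+\sum\delta_i\hs(u_i)$. Let $n\to\infty$.
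\end{proof}

\subsection{Differential equations for the critical orbit}
The role of the Riccati equation in the next proof is familiar from \cite{hj}.

\begin{proposition}\label{dense}
Let $0\neq P\in R$. Then $P[c_l]\neq0$ for infinitely many $l$ in each of the following cases:
\begin{enumerate}
\item $P$ involves only $X_0$ and $X_1$;
\item $\phi$ has wandering critical points in two different grand orbits.
\end{enumerate}
The same then holds for polynomials with coefficients in any extension of $\Kb$.
\end{proposition}

\begin{proof}
The last assertion follows by expanding the coefficients in a basis. We write $e_z$ for the local degree of $\phi$ at $z$, and first note that
\begin{equation}\label{noinvariant}
g\in\Kb(X_0)^\times,\quad g\circ\phi=\phi_x^n\,g\quad\Longrightarrow\quad n=0.
\end{equation}
Indeed, $\omega=(dX_0)^n/g$ is invariant, so $\ord_z\omega+n=e_z(\ord_{\phi(z)}\omega+n)$. We have $\ord_{c_l}\omega=0$ for large $l$. If $n\neq0$, then $\omega$ has a zero or a pole at every point of every $A_i$, which is absurd.

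Call $P\neq0$ \emph{semi-invariant} if $\phi^*P=\mu P$ for some multiplier $\mu\in\Kb(X_0)$. Order the monomials lexicographically with $X_1<X_2<\cdots$. By \eqref{chain}, $\phi^*$ changes a leading term $gX^\alpha$ into $(g\circ\phi)\phi_x^{|\alpha|}X^\alpha$. So, by \eqref{noinvariant}, a semi-invariant with multiplier $\phi_x^n$ has $|\alpha|=n$.

The elements vanishing on $c_l$ for all large $l$ form a proper $\phi^*$-stable ideal of $R$. If it is non-zero, its monic element with least leading monomial is semi-invariant. Thus, if the proposition fails, there are semi-invariants outside $\Kb(X_0)$. Let $P$ be a monic one with least leading monomial, and let $X_i$ be its highest variable. In case (1) we have $i=1$.

The leading coefficient of $P$ in $X_i$ is semi-invariant, so it equals $1$. Hence the multiplier is $\phi_x^n$, where $n=\deg_{X_i}P$. By minimality $P$ is not a $p$-th power, so there is a largest $m\geq0$ with $\partial_mP\neq0$, where $\partial_m=\partial/\partial X_m$. If $m=0$ then $p\mid n$. In all cases, differentiation gives $\phi_x\,\phi^*(\partial_mP)=\phi_x^n\,\partial_mP$. Minimality now forces $n=1$. So
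\begin{equation}\label{linear}
P=X_i+V(X_0,\dots,X_{i-1}),\qquad\phi^*V+\Theta_i=\phi_xV.
\end{equation}

\textbf{Case $i=1$.} An equation of the form \eqref{linear} holds in any of the standard charts of the source and target. It shows that a pole of $V$ of order $m$ at $\phi(z)$ gives a pole of order at least $e_zm$ at $z$. Summing the orders, we see that there is no pole in either chart. This means that $V$ is a polynomial of degree at most $2$. Evaluating \eqref{linear} at $\gamma$ gives $P[c_1]=0$, and so $P[c_l]=0$ for all $l\geq1$.

The $c_l$ thus solve one Riccati equation, so their cross-ratios have derivative zero. Move $c_1,c_2,c_3$ to $0,1,\infty$. Then all $c_l$ lie in $\PP^1(K_1^p)$, and hence $\phi$ is defined over $K_1^p$. This contradicts the choice of $K_1$.

\textbf{Case $i\geq2$.} We have $\partial_{i-1}\Theta_i=\phi_{xx}X_1+\psi(X_0)$ for a rational function $\psi$. So $U=\partial_{i-1}V$ satisfies
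\[U-\phi^*U=(\phi_{xx}X_1+\psi)/\phi_x.\]
If $\partial_mU\neq0$ for some $m\geq2$, the largest such $m$ gives a semi-invariant with multiplier $\phi_x^{-1}$, which is impossible. Hence $W=\partial_1U$ satisfies $W-\phi_x\,\phi^*W=\phi_{xx}/\phi_x$. Applying \eqref{noinvariant} to the leading coefficient shows that $W\in\Kb(X_0)$.

The form $\eta=W\,dX_0$ therefore satisfies $\eta-\phi^*\eta=d\log\phi_x$. Put $\sigma(z)=1+\ord_z(dX_0)+\res_z\eta\in\Kb$. Taking residues gives
\[\sigma(z)=e_z\,\sigma(\phi(z)),\qquad\sum_z(\sigma(z)-1)=-2.\]
Let $\Sigma$ be the finite set where $\sigma\neq1$. Choose wandering critical points $\gamma_1,\gamma_2$ in different grand orbits, each being the last critical point in its forward orbit. Let $e_1,e_2$ be their local degrees. Then $\phi(\gamma_m)\notin\Sigma$ and $\sigma(\gamma_m)=e_m$, so $\gamma_m\in\Sigma$.

Every non-critical point of $\phi^{-1}(\Sigma)$ lies in $\Sigma\setminus\{\gamma_1,\gamma_2\}$. The Hurwitz formula gives
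\[\tfrac12\big((d-1)|\Sigma|+2\big)+(e_1-1)+(e_2-1)\leq2d-2,\]
so $|\Sigma|\leq3$. If $|\Sigma|=2$, then $e_1+e_2\leq d<p$, while the sum formula gives $p\mid e_1+e_2$. If $|\Sigma|=3$, we may assume that $\phi^{-1}(\gamma_1)$ misses $\Sigma$. All points of this fibre then have the same local degree $e$, and $ee_1\equiv1\bmod p$. Now
\[(d-d/e)+\tfrac12(2d-1)+(e_1-1)+(e_2-1)\leq2d-2\]
gives $1<ee_1<d<p$, a contradiction.
\end{proof}

\subsection{Independence along subsequences}\label{sec:sequences}
Let $a_0,b_0$ be wandering post-critical points and let $l_n\to\infty$. With the scale $\lambda_n=d^{l_n}$, define
\[x_j=(\phi^{l_n-j}(a_0))_n,\qquad y_j=(\phi^{l_n-j}(b_0))_n\qquad(j\geq0).\]
Then $\phi^j(x_j)=x_0$, $\hs(x_j)=d^{-j}\hh(a_0)>0$ and $\hs(x_j^{[m]})\leq(m+1)\hs(x_j)$, and likewise for $y_j$. By \eqref{chain}, the field generated by $x_j,\dots,x_j^{[r]}$ over $\Kb$ is finite over the corresponding field for $j=0$. So the independence statements below do not depend on $j$.

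\begin{proposition}\label{one}
Let $\cK\supseteq\Kb$ be negligible. Then $x_j$ and $x_j^{[1]}$ are algebraically independent over $\cK$. In case (2) of Proposition \ref{dense}, so are all the $x_j^{[m]}$, $m\geq0$.
\end{proposition}

\begin{proof}
Since $\hs(x_0)>0$, the element $x_0$ is transcendental over $\cK$. Let $i\geq1$ be the least order of a relation $P$ among the $x_0^{[m]}$, and suppose that it is of the excluded kind. Choose $l\geq1$ with $P[c_l]\neq0$.

The irreducible relation $\Phi$ among $x_j,\dots,x_j^{[i]}$ involves $X_i$ and divides the numerator of $\phi^{j*}P$. So its degrees in $X_1,\dots,X_i$ are bounded independently of $j$. By Remark \ref{restriction}, its leading coefficient in $X_i$ is divisible by $X_0-a$ for every $a\in A_{j-l}$. Lemma \ref{height} gives $d^{j-l}\hs(x_j)=O(\hs(x_j))$, which is false for large $j$.
\end{proof}

\begin{proposition}\label{two}
Suppose that $a_0,b_0$ lie in different grand orbits and that $x_0,y_0$ are algebraically independent over $\Kb$. Then, for each $j$, all the $x_j^{[m]}$ and $y_j^{[m]}$ are algebraically independent over $\Kb$.
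\end{proposition}

\begin{proof}
Let $\kappa(r,s)$ be the height of the prime ideal of relations among $x_0,\dots,x_0^{[r]}$, $y_0,\dots,y_0^{[s]}$. Suppose that $\kappa$ is not identically zero.

\textbf{Step 1: two relations.} Assume that $\kappa\leq1$ everywhere. Then all relations are multiples of one irreducible polynomial $P$. We may take its coefficients in $K_1$, since an ultrapower of $K_1$ is linearly disjoint from $\Kb$. Some partial derivative of $P$ is non-zero. Say $\partial P/\partial X_i\neq0$, with $i$ maximal.

Let $q$ be a large power of $p$. The total Hasse derivative $P^{[q]}$ is a relation of degree at most $\deg P$, hence a constant multiple of $P$. But $\partial P^{[q]}/\partial X_{i+q}=\binom{i+q}{i}\partial P/\partial X_i\neq0$, a contradiction.

So there is a minimal pair $(r,s)$ with $\kappa(r,s)=2$. Proposition \ref{one} gives $r,s\geq1$, and then $\kappa(r-1,s)=\kappa(r,s-1)=1$. If $\kappa(0,s-1)=\kappa(r-1,0)=1$, the unique irreducible relation of order $(r-1,s-1)$ involves only $x_0$ and $y_0$, which is excluded. By symmetry we may assume $\kappa(0,s-1)=0$.

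Let $i$ be least with $\kappa(i,s-1)=1$, so that $1\leq i\leq r$. We obtain irreducible relations
\[P\in\Kb[X_0,\dots,X_i,Y_0,\dots,Y_{s-1}],\qquad Q\in\Kb[X_m\ (m\leq r,\ m\neq i),\,Y_0,\dots,Y_s],\]
involving $X_i$ and $Y_s$ respectively. Let $P_0$ be the leading coefficient of $P$ in $X_i$. By Proposition \ref{dense}, there are $l,l'\geq1$ with $(P_0PQ)[c_l,c_{l'}]\neq0$.

Fix a large $j$, and write $x=x_j$, $y=y_j$, $z=x^{[i]}$, $w=y^{[s]}$. Let
\[\pi_x=(x^{[m]})_{1\leq m\leq r,\,m\neq i},\qquad\pi_y=(y^{[m]})_{1\leq m<s},\qquad\pi=(\pi_x,\pi_y).\]
Then $(x,y,\pi)$ is a transcendence basis of $M=\Kb(x,y,\pi,z,w)$.

\textbf{Step 2: a lower bound.} Take $a\in A_{j-l}$ and $b\in A_{j-l'}$. Let $\nu=(\nu_1,\nu_2)$ be a valuation of $M$, trivial on $\Kb(\pi)$, with values in the lexicographically ordered group $\mathbb Q^2$, such that
\[\nu(y-b)=(1,0),\qquad\nu(x-a)=(0,1).\]
The value of $P_0$ on the derivatives of $x_0,y_0$ is a $\nu$-unit, since its residue is a polynomial in $\pi$ that specializes to $P_0[c_l,c_{l'}]$. Hence $x_0^{[i]}$ is $\nu$-integral, and \eqref{chain} gives $\nu_1(z)\geq0$. If $\nu(z)\geq0$, reducing the relation $P$ and arguing as in Remark \ref{restriction} gives $P[c_l,c_{l'}]=0$. Therefore $\nu_1(z)=0$ and $\nu_2(z)<0$.

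Next we show that $\nu_1(w)<0$. Otherwise we can reduce the relation $Q$ modulo $\nu_1$. The residues of $y_0,\dots,y_0^{[s]}$ are polynomials in $\pi_y$ that specialize to the derivatives of $c_{l'}$. So we get a non-zero relation over $\Kb(\pi_y)$ among the residues of the $x_0^{[m]}$ with $m\leq r$, $m\neq i$. On the other hand, $P_0$ is a unit, so the residue of $z$ is algebraic over $\Kb(\pi_y,x,\dots,x^{[i-1]})$. By \eqref{chain} and induction on $m$, the elements $x$ and $\pi_x$ are then algebraic over the field generated by $\pi_y$ and those residues. Since $\nu_1$ is trivial on $\Kb(x,\pi)$, the residues are algebraically independent over $\Kb(\pi_y)$, a contradiction.

It follows that $z,w$ are algebraically independent over $\Kb(\pi)$. Moreover, the valuation ring of $\nu$ on $\Kb(\pi,z,w)$ is that of the lexicographic degree in $(w,z)$, whatever $a$ and $b$ are. Different pairs $(a,b)$ give different extensions of this ring to $M$. Hence
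\[[M:\Kb(\pi,z,w)]\geq|A_{j-l}|\,|A_{j-l'}|\gg d^{2j}.\]

\textbf{Step 3: upper bounds.} Replace one entry $u$ of $(\pi,z,w)$ by $x$, and suppose that the result is a transcendence basis, generating a field $M_0$. Then $M=M_0(y,u)$. By \eqref{chain}, the pullbacks of $P$ and $Q$ under $\phi^j\times\phi^j$ are coprime over $\Kb(X_0,Y_0)$. They give two coprime equations for $(y,u)$ over $M_0$, of degree $O(d^j)$ in $y$ and $O(1)$ in $u$. By B\'ezout's theorem, $[M:M_0]=O(d^j)$.

Lemma \ref{height} now gives $d^{2j}\hs(x)=O(d^j(\hs(x)+\hs(y)))$. This is false for large $j$, since $\hs(y)/\hs(x)$ does not depend on $j$.
\end{proof}

\section{Bounding repeated and common prime divisors}\label{sec:divisors}

In this section we prove Theorem \ref{primitive}. Repeated and shared divisors will both be zeros of an auxiliary differential polynomial, and Section \ref{sec:jets} ensures that its value is not zero.

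\subsection{Repeated divisors}
The use of auxiliary differential polynomials goes back to Osgood \cite{osgood}. We allow the target to move, since Section \ref{sec:local} requires it.

\begin{proposition}\label{simple}
Fix a wandering post-critical point $c$. Let $(w,l)$ run through a sequence of vertices of $\T(\beta)$ and integers with $H(w)=o(d^l)$. Then $\phi^l(c)-w$ has $(1+o(1))N(w)\,d^l\,\hh(c)$ simple zeros on $K(w)$.
\end{proposition}

\begin{proof}
The function $g=\phi^l(c)-w$ has height $d^l\hh(c)+O(1)$. At a zero of $g$ we have $\ord g-1\leq\ord g'+\ord dt$, and $dt$ has $o(N(w)d^l)$ zeros. So it suffices to show that
\[I=\int\min\{v^+(g),v^+(g')\}\,dv=o(d^l).\]
In the second case of \eqref{dichotomy} we have $\beta'\neq0$, hence $g'=-w'\neq0$, and \eqref{derivative} applies. So let $K=K_1$, and suppose that $I\geq\varepsilon d^l$ along a subsequence. Use the notation of Section \ref{sec:sequences} with $a_0=c$, and let $\cK$ be the field of all elements with $\hs=0$.

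Fix $j$, put $q=d^j$ and $x=x_j$, and let $a_1,\dots,a_q$ be the points of $\phi^{-j}(w)$. By \eqref{derivative} and \eqref{genus}, all $a_i$ and $a_i'$ lie in $\cK$. Choose a non-zero $Q\in\cK[X_0,X_1]$ of degree at most $\sqrt{2q}$ that vanishes at the $q$ points $(a_i,a_i')$. By Proposition \ref{one}, $Q(x,x')\neq0$.

In the next estimates we ignore errors bounded by a fixed finite sum of terms $|v(u)|$ with $u\in\cK^\times$. Their integrals are $o(d^l)$. The zeros of $\phi^j(X)-w$ are the simple, finite zeros $a_i$. So, if $v(g)>0$, there is an $i$ with $v(x-a_i)\geq v(g)$. Write $g=(x-a_i)U(x)$. Then $U(x)$ is a unit, and the chain rule gives
\[g'=(x'-a_i')\cdot(\text{unit})+(x-a_i)\cdot(\text{integral element}).\]
Thus $x-a_i$ and $x'-a_i'$ have valuation at least $\min\{v(g),v(g')\}$. When this minimum is positive, it also bounds $v(Q(x,x'))$ from below. Therefore
\[\varepsilon\leq\hs(Q(x,x'))\leq3\sqrt{2q}\;\hh(c)/q,\]
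which is false for large $j$.
\end{proof}

\subsection{Algebraically dependent orbits}
We keep the notation of Section \ref{sec:sequences}. The use of Galois closures of genus at most one follows Pakovich's work in characteristic zero \cite{pakovich}.

We need the following observation. The blocks of $\Aut(\T_n)$ on the leaves are the leaf sets of subtrees. Hence:
\begin{equation}\label{blocks}
\parbox{0.82\textwidth}{if $\T(x_i)$ has Galois group $\Aut(\T(x_i))$ over a field $M\ni x_i$, then the finite extensions of $M$ inside $\bigcup_jM(x_j)$ are the fields $M(x_j)$, $j\geq i$.}
\end{equation}

\begin{lemma}\label{curve}
If $x_0,y_0$ are algebraically dependent over $\Kb$, then the irreducible curve on which $(x_0,y_0)$ lies is periodic under $\phi\times\phi$.
\end{lemma}

\begin{proof}
Put $M_{j,m}=\Kb(x_j,y_m)$. This field is separable over $\Kb(x_j)$. Otherwise, differentiating the irreducible relation between $x_j$ and $y_m$ would make $x_j^{[1]}$ algebraic over $\Kb(x_j)$, against Proposition \ref{one}.

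We claim that $M_{j,m}$ has genus at most one. Our sequence gives infinitely many points $P_n$ on its smooth model over some global field $F'$. If the genus is at least two, Samuel's theorem \cite{samuel} says that the curve is defined over the constant field, after enlarging $F'$. By de Franchis' theorem, for each power $q$ of $p$ all but finitely many of its $F'$-points are defined over $F'^q$. So the coordinates of $P=(P_n)$ come from $(K_1^\sep)^p$ and have derivative zero. Since $x_j\in\Kb(P)$, linear disjointness gives $x_j\in K_1^\sep(P)$. Then $x_j^{[1]}\in\Kb(P)$, again contradicting Proposition \ref{one}.

Fix $m$, and let $\widehat M_j$ be the Galois closure of $M_{j,m}/\Kb(x_j)$. For large $j$ its group $\Lambda$ is independent of $j$, and $\widehat M_{j+1}=\widehat M_j(x_{j+1})$ has degree $d$ over $\widehat M_j$. By Castelnuovo's inequality \cite[Theorem 3.11.3]{stich}, the genus of $\widehat M_j$ is bounded. The Hurwitz formula then shows that it is at most one. If it were one for some large $j$, all $\widehat M_{j+i}/\widehat M_j$ would be unramified, and $\phi$ would be post-critically finite. So it is zero, and $\widehat M_j/\Kb(x_j)$ has at most three branch points.

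The map $\phi^4$ has at least four critical values, so one of them is not a branch point. All $|\Lambda|$ places above it ramify in $\widehat M_{j+4}$, whence $|\Lambda|\leq2d^4$. This bound is independent of $m$. Therefore, for some $m$, every $y_j$ lies in $\bigcup_iM_{i,m}$.

Since $\phi$ is full, the Galois group of $\T(x_0)$ over $M_{0,m}$ contains some $\St(i)$. So \eqref{blocks} applies to $M=M_{i,m}$. As $[M(y_j):M]\leq d^j$, we get $y_j\in M_{i+j,m}$. Thus $y_j$ has bounded degree over $\Kb(x_j)$. By symmetry, the irreducible curves $C_j$ through $(x_j,y_j)$ have bounded bidegree.

All $C_j$ are defined over a global field $F_1$ over which $\phi,a_0,b_0$ are defined. Fix $u\in F_1$. If $(u,\tilde u)\in C_j$, then $\tilde u$ has bounded degree over $F_1$. It also has bounded height, because $(\phi^j(u),\phi^j(\tilde u))\in C_0$. So $\tilde u$ lies in a finite set independent of $j$. Using sufficiently many $u$ and B\'ezout's theorem, we see that there are only finitely many curves $C_j$. Since $\phi\times\phi$ maps $C_{j+1}$ onto $C_j$, the curve $C_0$ is periodic.
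\end{proof}

\subsection{Common divisors}
The next proof is inspired by Demailly's existence theorem for Green--Griffiths jet differentials \cite{demailly}. In our situation a count of partitions suffices.

\begin{proposition}\label{gcd}
Let $a_0,b_0$ be wandering post-critical points in different grand orbits, and suppose that $\beta$ is not special. Then $\phi^l(a_0)$ and $\phi^l(b_0)$ both meet $\beta$ at only $o(d^l)$ places.
\end{proposition}

\begin{proof}
Suppose that there are at least $\varepsilon d^l$ such places along a sequence $l=l_n$. If $x_0,y_0$ are algebraically dependent, their curve is periodic by Lemma \ref{curve} and is not the diagonal. It therefore misses $(\beta,\beta)$, and the places in question lie in a fixed finite set. So $x_0,y_0$ are independent, and Proposition \ref{two} applies.

The polynomials in $X_1,X_2,\dots$ of weight at most $m$ form a vector bundle $\mathcal E$ on $\PP^1_k$, with transition maps given by the chain rule. Its rank $\Pi(m)$ is the number of partitions of integers $\leq m$. Filtering by the number of factors, we get one graded piece $\mathcal O(-2\ell)$ for each partition with $\ell$ parts.

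The mean number of parts of a partition of $m$ is asymptotic to $\frac{\sqrt{6m}}{2\pi}\log m$ by \cite{kl}. By \cite{hr}, $\Pi(m)$ is asymptotic to a constant times $m^{-1/2}\exp(\pi\sqrt{2m/3})$. Put
\[\nu=\lceil\tfrac1{10}\sqrt m\log m\rceil,\qquad V=H^0(\PP^1_k,\mathcal E(20\nu)).\]
For large $m$, these estimates and Riemann--Roch give
\[\dim V\geq\sqrt m\,\Pi(m),\qquad\Pi(m+\nu)\leq m^{1/7}\Pi(m).\]

Fix $j$, and a non-zero $G\in K_1[X]$ vanishing on $\phi^{-j}(\beta)$. We look for $Q\in K_1\otimes_k V\otimes_k V$, viewed as a polynomial in the $X_i$ and $Y_i$, whose total Hasse derivatives satisfy
\begin{equation}\label{vanishing}
Q^{[i]}\in(G(X_0),G(Y_0))\qquad(0\leq i<\nu).
\end{equation}
These conditions are linear over $K_1^q$, where $q>\nu$ is a power of $p$. The space of unknowns has $K_1$-dimension at least $m\Pi(m)^2$. The conditions take values in a space of $K_1$-dimension
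\[\nu(\deg G)^2\,\Pi(m+\nu)^2=o(m\Pi(m)^2).\]
So for large $m$ there is a solution $Q\neq0$, which we fix.

Put $x=\phi^{l-j}(a_0)$ and $y=\phi^{l-j}(b_0)$. By Proposition \ref{two}, $Q[x,y]\neq0$ for infinitely many $l$ in our sequence. We count its zeros and poles on $K_1$, whose places correspond bijectively to those of $K$. By the definition of $V$, it has at most $20\nu(h(x)+h(y))+O(1)$ poles. The bounded term accounts for the coefficients of $Q$ and for the finitely many places where $t_1$ does not give a local parameter.

Outside a fixed finite set, $G(x)$ and $G(y)$ vanish at each of our places. There $Q[x,y]$ vanishes to order at least $\nu$, by \eqref{vanishing}. Hence $\varepsilon\leq20d^{-j}(\hh(a_0)+\hh(b_0))$, which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primitive}]
By Proposition \ref{simple} with $w=\beta$, it suffices to show that there are $o(d^n)$ places where $\beta$ meets both $\phi^n(c)$ and a different point $\phi^m(\gamma_1)$, with $\gamma_1$ critical and $1\leq m\leq n+L$.

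Preperiodic critical points contribute $O(1)$ places. The indices $m\leq n-s$ contribute $O(d^{n-s})$. Since $s$ is arbitrary, we may fix a wandering $\gamma_1$ and the difference $m-n$. If $\gamma_1$ and $c$ lie in different grand orbits, Proposition \ref{gcd} applies. Otherwise, for large $n$, one of the two points is the image of the other under a fixed iterate $\phi^r$ with $r\geq1$. Outside $S$, the points $\phi^r(\beta)\neq\beta$ then meet at each place in question, so there are $O(1)$ such places.
\end{proof}

\begin{remark}\label{weaker}
Besides the non-periodicity of $\beta$, we used only that $(\beta,\beta)$ lies on none of the curves of Lemma \ref{curve} with $a_0,b_0$ in different grand orbits.
\end{remark}

\section{Galois groups of deep vertices}\label{sec:local}

This section proves the following theorem.

\begin{theorem}\label{local}
For every $L$, all but finitely many vertices $w$ of $\T(\beta)$ satisfy $G_L(w)=\Aut(\T_L(w))$.
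\end{theorem}

We show that every branch acquires ramification, and that inertia elements are equidistributed. This forces a long run of irreducible steps. Proposition \ref{simple} then supplies enough new ramification for the run to continue forever.

\subsection{Inertia}
Let $c$ be a wandering post-critical point. The vertices of $\T^c=\T(c+s^E)$ are power series in $K^\sep[[s]]$. Multiplying $s$ by a primitive $E$-th root of unity gives an automorphism $\tau_c$ of $\T^c$. It generates the inertia group at $Z=c$, and it commutes with $\Gal(K^\sep/K)$.

\begin{lemma}\label{inertia}\leavevmode
\begin{enumerate}
\item Let $v$ lie outside $S$, and suppose that $c$ is integral at $v$ and meets no other critical value of $\phi^j$. Let $z$ be a vertex of $\T(\beta)$ with $v(z-c)>0$. Substituting $s=(z-c)^{1/E}$ gives an isomorphism $\iota_v\colon\T^c_j\to\T_j(z)$. The inertia group of $v$ over $K(z)$ acts through powers of $\tau_v=\iota_v\tau_c\iota_v^{-1}$. If $z-c$ has a simple zero on $K(z)$ at $v$, then $\tau_v\in G_j(z)$.
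\item There is a constant $C$ such that, for all $v$ and $j$, the vertices of $\T_j^c$ converge on the disc $v(s)>Cd^{3j}$ and have valuation at least $-Cd^{3j}$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a vertex of level $i\leq j$, put $\zeta=\xi(0)$, and write $\phi^i(X)-c=(X-\zeta)^eg(X)$ with $g(\zeta)\neq0$. Then $\xi$ is obtained by inverting
\begin{equation}\label{puiseux}
(X-\zeta)\,g(X)^{1/e}=s^{E/e}.
\end{equation}

(1) Use the coordinate $1/X$ if $\zeta$ is not integral. The degree $\bar e$ of $\phi^i$ on the residue disc of $\zeta$ is prime to $p$. So this disc contains $\bar e-1$ critical points and $\bar e$ preimages of $c$, counted with multiplicity. All these critical points map to $c$. Hence $\zeta$ is the only preimage of $c$ in the disc, and $g$ is a unit there.

It follows that $\zeta$, and by \eqref{puiseux} all coefficients of $\xi$, are integers of the completion $K_v$. So the substitution converges and gives the stated isomorphism. Inertia acts through its action on $(z-c)^{1/E}$, which proves the remaining claims.

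(2) The zeros and poles of $\phi^i-c$ have bounded height and degree at most $d^j$. Its leading coefficient has height $O(d^j)$. We use $|v(u)|\leq[K(u):K]h(u)$. This shows that $|v(\zeta)|$ and $|v(g(\zeta))|$ are $O(d^{3j})$, and that $g$ has no zero or pole on a disc $v(X-\zeta)>O(d^{2j})$. Since $p\nmid e$, the left side of \eqref{puiseux} maps this disc isomorphically onto a disc, and the claim follows.
\end{proof}

Let $S_j(c)$ consist of $S$ and the places where $c$ meets another critical value of $\phi^j$ or one of $\infty,\phi(\infty),\dots,\phi^j(\infty)$. Then $|S_j(c)|=O(d^j)$. Outside $S_j(c)$, the vertices of $\T_j^c$ have integral coefficients.

Let $\mathcal C$ be the set of wandering post-critical points $c$ that lie in the strict forward orbit of every critical point of their grand orbit. It contains all but finitely many post-critical points. Let $\cN$ be the closed normal subgroup of $\Aut(\T)$ generated by the conjugacy classes of the $\tau_c$ with $c\in\mathcal C$. Write $\cN_L$ for its image in $\Aut(\T_L)$.

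\begin{lemma}\label{open}
There is $L_0\geq1$ such that $\cN\supseteq\St(L_0-1)$.
\end{lemma}

\begin{proof}
A non-trivial closed normal subgroup of $\Aut(\T)$ contains the commutator subgroup of some $\St(\ell)$; see \cite[proof of Theorem 4]{grig}. The abelianization of $\St(\ell)$ has exponent $2$. So the fixed field of $\cN$ is an abelian extension of exponent $2$ of a finite extension of $\Kb(Z)$. It ramifies over finitely many points only. By Kummer theory it is finite, so $\cN$ is open.
\end{proof}

\subsection{Equidistribution of inertia}
The next proposition is a quantitative, one-sided form of the equidistribution of small points, in the spirit of \cite{suz}. We prove it directly because the curve involved varies.

\begin{proposition}\label{equi}
Fix a wandering post-critical point $c$ and an integer $r$. Let $z$ run through a sequence of vertices of $\T(\beta)$ with $N=N(z)\to\infty$, let $j=o(\log N)$, and let $\mathbf x$ be an $r$-tuple in $\T_j(z)$. Let $\Omega$ be the set of images of $\mathbf x$ under all isomorphisms $\T_j(z)\to\T_j^c$. Let $\Omega'\subseteq\Omega$ be stable under $\tau_c$ and $\Gal(K^\sep/K)$. Denote by $U$ the set of $v$ outside $S_j(c)$ with $v(z-c)>0$ and $\iota_v^{-1}(\mathbf x)\in\Omega'$. Then
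\[\int_Uv(z-c)\,dv\leq(\hh(c)+o(1))\frac{|\Omega'|}{|\Omega|}.\]
\end{proposition}

\begin{proof}
We may assume $\Omega'\neq\emptyset$. Note that $\Delta=|\Omega|\leq d^{rj}=N^{o(1)}$. Fix $0<\varepsilon<1$ and $v_0\in S$, and put
\[m=\lfloor\tfrac1{10}\log_dN\rfloor,\quad D=d^m,\quad a=\lfloor D^{3/2}\rfloor,\quad\nu=\Big\lfloor\frac{(1-\varepsilon)\,a\Delta}{|\Omega'|\,\hh(c)}\Big\rfloor.\]
Write $\phi^m=A/B$, using the $m$-th iterate of the fixed lift.

Let $\mathbf X$ be a tuple in $\T_j(Z)$ of the same shape as $\mathbf x$. Since $\phi$ is full, $K(Z,\mathbf X)$ has degree $\Delta$ over $K(Z)$, and $(z,\mathbf x)$ is a point of the corresponding curve. Choose a basis of $\Delta$ monomials $\mathbf X^\alpha$ of degree less than $\Delta$. Consider the functions
\[Q=\sum_{0\leq i,n<D}\sum_\alpha q_{i,n,\alpha}\,A(Z)^iB(Z)^{D-1-i}Z^n\mathbf X^\alpha,\]
where $q_{i,n,\alpha}\in K$ has a pole of order at most $a$ at $v_0$ and no other pole. The displayed products are linearly independent over $K$. So these functions form a $k$-space of dimension $(1+o(1))aD^2\Delta$.

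We require that $Q(c+s^E,\omega)\equiv0\bmod s^{E\nu}$ for every $\omega\in\Omega'$. The family of these truncated series is invariant under $\tau_c$ and $\Gal(K^\sep/K)$. The invariant families form a $K$-space $W$ of dimension $|\Omega'|\nu$.

Let us bound the coefficients of these series. Put $R_v=0$ outside $S_j(c)$, and $R_v=C(m+d^{3j})$ on $S_j(c)$, with $C$ large. On the disc $v(s)>R_v$ we have
\[\min\{v(A(c+s^E)),v(B(c+s^E))\}=\min\{v(A(c)),v(B(c))\}.\]
Indeed, each application of the lift loses a bounded amount of relative precision at places of $S$, and none elsewhere. The right side sums to $-h(\phi^m(c))$ over all places. By Lemma \ref{inertia}(2) and Cauchy's estimate, the coefficients of order less than $E\nu$ have valuation at least $-b_v$. Here $b_v$ depends only on the place of $K$, vanishes for almost all places, and satisfies
\[b=\sum_vb_v\leq a+D\,h(\phi^m(c))+O(D)+\nu N^{o(1)}=(1+o(1))D^2\hh(c).\]

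The elements of $W$ obeying these bounds form a $k$-space of dimension at most $(b+1)\dim_KW$. To see this, impose vanishing at $\lfloor b\rfloor+1$ places with $b_v=0$. Each place costs at most $\dim_KW$ conditions, and the product formula then forces the element to be zero. So our requirement amounts to at most $(1-\varepsilon+o(1))aD^2\Delta$ conditions, and it has a solution $Q\neq0$.

As a function on the curve, $Q$ has degree at most $\Delta D^2+r\Delta^2<N$. Hence $Q(z,\mathbf x)\neq0$. For $v\in U$ we have $v(Q(z,\mathbf x))\geq\nu\,v(z-c)$. Estimating term by term at the other valuations, the product formula gives
\[\nu\int_Uv(z-c)\,dv\leq a+D\,h(\phi^m(z))+D\,h(z)+\Delta\sum_ih(x_i).\]
The level of $z$ is at least $\log_dN\geq m$, so $\phi^m(z)$ is a vertex and all these heights are bounded. The right side is thus $(1+o(1))a$. Since $\varepsilon$ is arbitrary, we are done.
\end{proof}

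The places in $S_j(c)$ are handled by the following estimate.

\begin{lemma}\label{fewplaces}
Let $z$ be a vertex of $\T(\beta)$ with $N=N(z)\geq2$, let $c\in K$, and let $v_0\notin S$ be a place of $K$. Then $z$ meets $c$ at $O(\sqrt{N\log N})$ places of $K(z)$ above $v_0$, uniformly in $z$, $c$ and $v_0$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_N$ be the conjugates of $z$, and let $g_v$ be the dynamical Green's function of $\phi$ at a place $v$ of $K$. Put $\Sigma_v=\sum_{i\neq j}g_v(z_i,z_j)$. The product formula gives $\sum_v\Sigma_v=2N(N-1)\hh(z)$. This is $O(N)$, because $N\hh(z)\leq\hh(\beta)$. For $v\in S$, Baker's theorem \cite[Theorem 1.1]{baker} states that $\Sigma_v\geq-O(N\log N)$. For $v\notin S$, the function $g_v$ is minus the logarithm of the chordal distance, so it is non-negative. Hence $\Sigma_{v_0}=O(N\log N)$.

Two places as in the statement, with ramification indices $e$ and $e'$, contribute at least $ee'/\max\{e,e'\}\geq1$ to $\Sigma_{v_0}$. The claim follows.
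\end{proof}

\subsection{Growth of the genus}
A \emph{branch} is a sequence $\beta=\beta_0,\beta_1,\dots$ with $\phi(\beta_{n+1})=\beta_n$.

\begin{lemma}\label{growth}
Along every branch, $H(\beta_n)\to\infty$.
\end{lemma}

\begin{proof}
The sequence is non-decreasing, so suppose that it is bounded. We use the scale $\lambda_n=1$ and the negligible field $k$. Put $z_j=(\beta_{n+j})_n$ and $z_j'=(\beta_{n+j}')_n$. By \eqref{derivative}, $\hs(z_j)$ and $\hs(z_j')$ are bounded independently of $j$. The $\beta_n$ are distinct, so $z_0$ is transcendental over $K$. The chain rule gives
\begin{equation}\label{first}
z_0'=(\phi^j)_x(z_j)\,z_j'+\psi_j(z_j),
\end{equation}
where $(\phi^j)_x$ and $\psi_j$ are rational functions of degree at most $2d^j$.

If $z_0'$ is transcendental over $K(z_0)$, put $\mathbf u=(z_0,z_0')$ and call every $l\geq1$ good. Otherwise put $\mathbf u=(z_0)$, let $P(z_0,z_0')=0$ be the irreducible relation over $K$, and call $l\geq1$ good if $P(c_l,c_l')\neq0$. Infinitely many $l$ are good. For $K=K_1$ this is Proposition \ref{dense}. In the other case of \eqref{dichotomy}, it holds because $c_l'=0$ and $z_0'\neq0$.

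The field $M=K(z_j,z_0')$ is a function field of one variable over $k(\mathbf u)$. Let $l\leq j$ be good and let $a\in A_{j-l}$. Extend the place $z_j=a$ of $K(z_j)$ to $M$, trivially on $K(z_0')$ in the transcendental case. Since $c_l\notin k$, this place is trivial on $k(\mathbf u)$. Its degree over $k(\mathbf u)$ is at least $[K(a):k(c_l)]=N(a)h(c_l)$.

This place is a pole of $z_j'$. Otherwise \eqref{first} shows that $z_0'$ reduces to $c_l'$, which is impossible in both cases. The sets $A_{j-l}$ are disjoint, so
\[[M:k(\mathbf u,z_j')]\geq\sum_{l\leq j\text{ good}}|A_{j-l}|\,h(c_l)\gg d^j\,\#\{l\leq j\text{ good}\}.\]
If we replace one entry of $(\mathbf u,z_j')$ by $t$, then by \eqref{first} the corresponding degree is infinite or $O(d^j)$. Lemma \ref{height}, with $j\to\infty$, gives $h(t)=0$. This is absurd.
\end{proof}

\subsection{The proof of Theorem \ref{local}}
Fix $L\geq L_0$.

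\textbf{Step 1.} \emph{There is $\varepsilon>0$ with the following property. If $w$ is a vertex and $z\in\phi^{-l}(w)$, with $N(z)=d^lN(w)$ and $H(w)\leq\varepsilon d^l$, then $G_L(z)\supseteq\cN_L$.}

Only finitely many $\tau_c$ act non-trivially up to level $L$. So, if the claim fails, there are $c\in\mathcal C$ and a sequence with $H(w)=o(d^l)$ for which $G_L(z)$ misses a conjugate of $\tau_c$. Here $l\to\infty$, and so $N(z)\to\infty$.

Outside $S_L(c)$ and the poles of $w$, good reduction gives
\[v^+(\phi^l(c)-w)=\sum_{u\in\phi^{-l}(w)}v^+(u-c).\]
The points $u$ are the conjugates of $z$ over $K(w)$. So each such simple zero of $\phi^l(c)-w$ lies below a simple zero of $z-c$ on $K(z)$. By Proposition \ref{simple}, the simple zeros of $z-c$ outside $S_L(c)$ contribute at least $\hh(c)-o(1)$ to $\int v^+(z-c)\,dv$. At all of them $\tau_v\in G_L(z)$.

Apply Proposition \ref{equi} to the tuple of all leaves of $\T_L(z)$. Let $\Omega'$ correspond to the isomorphisms that carry $\tau_c$ into $G_L(z)$. Then $\Omega'\neq\Omega$, and $|\Omega|=|\Aut(\T_L)|$ is fixed. We obtain $\hh(c)\leq(1-1/|\Omega|)\hh(c)$, a contradiction.

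\textbf{Step 2.} \emph{Every branch contains a vertex $w$ such that, for some $l$, the set $\phi^{-l}(w)$ is one Galois orbit over $K(w)$ and $H(w)/d^l$ is as small as we please.}

Put $K_n=K(\beta_n)$ and $N_n=N(\beta_n)$ in this step. Let $\rho_n$ be the contribution of the places outside $S$ to $H(\beta_{n+1})-H(\beta_n)$ in the Hurwitz formula. By tameness, the places above $S$ contribute at most $|S|$ along the whole branch. So Lemma \ref{growth} gives $\sum\rho_n=\infty$. Now $\rho_n=0$ unless $N_{n+1}\geq2N_n$. Hence $N_n\to\infty$, and
\[\rho_n\geq(\log N_n)^{-2}\quad\text{for infinitely many }n.\]
For such an $n$ put $z=\beta_n$, $N=N_n$, $j=\lceil(\log\log N)^3\rceil$ and $x=\beta_{n+j}$.

At each place counted in $\rho_n$, the point $z$ meets a wandering critical value $c$ of $\phi$. By Lemma \ref{fewplaces}, those above $S_j(c)$ contribute at most $N^{-1/2+o(1)}$. So, for one such $c$,
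\[\int_{U_0}v(z-c)\,dv\gg(\log N)^{-2},\]
where $U_0$ is the set of $v$ outside $S_j(c)$ at which $v(z-c)>0$ and $K_{n+1}/K_n$ ramifies.

For $v\in U_0$, some inertia element over $K_n$ moves $\beta_{n+1}$. By Lemma \ref{inertia}, some power of $\tau_v$ therefore sends $x$ to a $K_n$-conjugate $y$ that does not descend from $\beta_{n+1}$. There are at most $N_{n+j}/N_n$ possible $y$. Choose one that accounts for the largest part of the integral.

Apply Proposition \ref{equi} to $(x,y)$, with $\Omega'$ the set of pairs in $\Omega$ of the form $(\xi,\tau_c^i\xi)$. We have $|\Omega'|\leq Ed^j$ and $|\Omega|=(d-1)d^{2j-1}$. Therefore
\[N_{n+j}/N_n\gg d^j(\log N)^{-2}.\]
So only $O(\log\log N)$ of the $j$ steps from $K_n$ to $K_{n+j}$ have degree less than $d$. There is thus a run of $l\gg(\log\log N)^2$ consecutive steps of degree $d$, starting at some vertex $w$. By \eqref{genus}, $H(w)=O(\log N)=o(d^l)$.

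\textbf{Step 3.} Take $w$ and $l\geq L$ as in Step 2, with $H(w)\leq\varepsilon d^{l-L}$. Step 1 applies to every $z\in\phi^{-(l-L+1)}(w)$. By Lemma \ref{open}, $\cN_L$ contains all automorphisms of $\T_L$ that fix level $L-1$. So $\phi^{-(l+1)}(w)$ is again one orbit. By induction, all levels of $\T(w)$ are single orbits, and $G_L(z)\supseteq\cN_L$ for all but finitely many $z$ in $\T(w)$.

The space of branches is compact, so finitely many such $w$ meet every branch. Hence $G_L(z)\supseteq\cN_L$ for all but finitely many $z$ in $\T(\beta)$. Finally, apply this with $L+L_0$ in place of $L$. Since $\cN\supseteq\St(L_0)$, every $u\in\phi^{-L_0}(z)$ then has $G_L(u)=\Aut(\T_L(u))$. \qed

\section{The proof of Theorem \ref{main}}\label{sec:main}

Clearly (2) implies (1).

Assume (1). Over any finite extension $F'$ of $F$, the image contains some $\St(n)$. So, for a deep vertex $w$, the Galois group of $\T_L(w)$ over $F'(w)$ is $\Aut(\T_L)$. This group embeds in that of $\T_L(Z)$ over $F'(Z)$. For suitable $F'$, the latter equals the group over $\Kb(Z)$. Thus $\phi$ is full.

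An open subgroup fixes no branch, so $\beta$ is not periodic. Suppose that $(\beta,\beta)$ lies on a curve $C$ of period $r$ other than the diagonal. Then $C$ is neither vertical nor horizontal. Choose a backward orbit $(a_n,b_n)\in C$ of $(\beta,\beta)$ under $(\phi\times\phi)^r$. The $a_n$ are distinct, so $a_n\neq b_n$ for large $n$. The two branches therefore separate, and openness gives $[F(a_n,b_n):F(a_n)]\to\infty$. But this degree is bounded on $C$. This proves (3).

Now assume (3). Statement (2) is unaffected by the normalizations of Section \ref{sec:jets}, so we adopt them. Put $G=G_\infty^\geo(\phi,\beta)$ and $L=L_0$. By Theorem \ref{local}, there is $m$ such that $G_L(z)=\Aut(\T_L(z))$ for every vertex $z$ of level at least $m$. In particular, if $w$ has level $m$, its stabilizer is transitive on each level of $\T(w)$.

Fix such a $w$, and fix $c\in\mathcal C$. By Proposition \ref{simple}, $\phi^{n-m}(c)$ meets $w$ above $\gg d^n$ places of $K$. At those outside $S$, the point $\phi^n(c)$ meets $\beta$. Theorem \ref{primitive} accounts for all but $o(d^n)$ of the places where this happens. So for large $n$ we can choose $v$ outside $S$ such that:
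\begin{itemize}
\item $\phi^{n-m}(c)$ meets $w$, and the vertices of level $m$ have distinct reductions;
\item $\beta$ is integral and $\phi^n(c)-\beta$ has a simple zero;
\item no other critical value of $\phi^{n+L}$ meets $\beta$.
\end{itemize}
Apply Lemma \ref{inertia} to $\phi^n(c)$ and $\beta$. It gives an element $\tau_v\in G_{n+L}(\beta)$.

Since $c\in\mathcal C$, the map $\phi^n$ is unramified at $c$. Also, every backward orbit of $\phi^n(c)$ that reaches a critical point passes through $c$ first. Hence $\tau_v$ is supported on one subtree $\T_L(z)$, where $z$ is the vertex of level $n$ that meets $c$. It acts there as a conjugate of $\tau_c$. Our choice of $v$ places $z$ in $\T(w)$.

Conjugating by the stabilizer of $z$ gives all conjugates of $\tau_c$ supported on $\T_L(z)$. Conjugating by the stabilizer of $w$ gives the same at every vertex of $\T(w)$ of level $n$ in $\T(\beta)$. Only finitely many $w$ and $c$ are relevant. So, for all large $n$, the group $G_{n+L}(\beta)$ contains the product of the copies of $\cN_L$ at all vertices of level $n$.

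By Lemma \ref{open}, it then contains the kernel of $\Aut(\T_{n+L})\to\Aut(\T_{n+L-1})$. The index of $G_n(\beta)$ is therefore eventually constant, and $G$ has finite index. \qed

\section{Quadratic maps: the finite index conjecture}\label{sec:quadratic}

It remains to make condition (3) of Theorem \ref{main} explicit when $d=2$.

\begin{proof}[Proof of Theorem \ref{quadratic}]
By a theorem of Pink \cite{pink}, $\phi$ is full if and only if neither (1) nor (2) holds. We recall the reason. A closed subgroup of $\Aut(\T)$ is the whole group exactly when the sign characters of the levels are independent on it. Over $\Kb(Z)$, the $n$-th sign character is branched along $[\phi^n(\gamma_1)]+[\phi^n(\gamma_2)]$ modulo $2$. These divisors are dependent over $\mathbb F_2$ exactly in cases (1) and (2).

In cases (3) and (4), the point $\beta$ is special. So each of the four conditions implies infinite index, by Theorem \ref{main}.

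Conversely, suppose that the index is infinite and that (1), (2) and (3) fail. By Remark \ref{weaker} and the proof of Theorem \ref{main}, both critical points are wandering, they lie in different grand orbits, and $(\beta,\beta)$ lies on a curve $C_0$ as in Lemma \ref{curve}. We use the notation of its proof.

We claim that $\Lambda=1$. For large $j$, the set $B_j$ of branch points of $\widehat M_j/\Kb(x_j)$ has at most three elements. We have $\phi(B_{j+1})\subseteq B_j$, and $B_{j+1}$ contains every non-critical preimage of a point of $B_j$. If $\Lambda\neq1$, these sets are non-empty, so there is a backward orbit $b_j\in B_j$. Since $\hh(b_j)\to0$ and both critical points wander, $b_j$ is not post-critical for large $j$. Then $|B_{j+2}|\geq4$, a contradiction.

By symmetry, $\bigcup_j\Kb(x_j)=\bigcup_j\Kb(y_j)$. By \eqref{blocks} and a comparison of degrees, there is $s\in\mathbb Z$ with $\Kb(x_j)=\Kb(y_{j+s})$ for all large $j$. Exchanging $x$ and $y$ if necessary, we assume $s\geq0$. Write $y_{j+s}=\mu_j(x_j)$, where $\mu_j$ is a M\"obius transformation. Then
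\[\phi\circ\mu_{j+1}=\mu_j\circ\phi.\]

This identity shows that $\mu_{j+1}$ preserves $\{\gamma_1,\gamma_2\}$. Iterating it, we see that $\mu_j$ preserves $\{\phi^i(\gamma_1),\phi^i(\gamma_2)\}$ for every $i\geq1$. The grand orbits of $a_0$ and $b_0$ differ, so $\mu_j$ is not the identity. It therefore swaps all but at most one of these pairs. Consequently all $\mu_j$ equal one involution $\mu$, which commutes with $\phi$.

Thus $C_0$ is the graph of $\mu\circ\phi^s$. From $\mu(\phi^s(\beta))=\beta$ we get $\phi^{2s}(\beta)=\beta$. Since $\beta$ is not periodic, $s=0$. So $\mu(\beta)=\beta$, which is condition (4).
\end{proof}

\end{document}
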